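\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\qn}{\mathfrak{q}(n)}
\newcommand{\V}{\mathbf{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fh}{\widehat{\mathcal{F}}}
\newcommand{\msA}{\mathsf{A}}
\newcommand{\msC}{\mathsf{C}}
\newcommand{\msE}{\mathsf{E}}
\newcommand{\msH}{\mathsf{H}}
\newcommand{\msR}{\mathsf{R}}
\newcommand{\msS}{\mathsf{S}}
\newcommand{\msc}{\mathsf{c}}
\newcommand{\mse}{\mathsf{e}}
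\newcommand{\mss}{\mathsf{s}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\tI}{\mathtt{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\ot}{\otimes}
\newcommand{\ul}{\underline}

\title[Queer arc superalgebras]{Queer arc superalgebras and the representations of $Q(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct positively graded diagram superalgebras $\msA_\ell$, which we call queer arc superalgebras. They are relatives of Khovanov's arc algebras in which strands may end on a wall. We prove that every block of atypicality $\ell$ in the category of finite-dimensional complex representations of the queer supergroup $Q(n)$ is equivalent to the category of finite-dimensional modules over $\msA_\ell$ when $n-\ell$ is even, and over its Clifford twist when $n-\ell$ is odd. This describes the category for all $n$, and it is the type $\mathsf Q$ counterpart of the theorem of Brundan and Stroppel for $GL(m|n)$. As an application, we determine the extensions between all simple $Q(n)$-modules, up to parity.
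\end{abstract}

\maketitle

\section*{Introduction}

Diagram algebras enter representation theory through {\it Schur-Weyl duality}, as centralizers of actions on tensor space. For supergroups these actions are not semisimple, and a presentation of the centralizer is only a first step. What one wants in the end is a diagram algebra that describes the whole category of representations.

The model case is $GL(m|n)$, whose centralizer on mixed tensor space is a quotient of the walled Brauer algebra. Brundan and Stroppel \cite{BS1,BS2} showed that both the walled Brauer algebra and the category of finite-dimensional $GL(m|n)$-modules are governed by generalizations of Khovanov's {\it arc algebra} \cite{Kh}. Descriptions of the same kind were later found by Ehrig and Stroppel \cite{ES} for the orthosymplectic supergroups, and by Nehme \cite{Ne} for the periplectic ones.

The remaining classical series is the {\it queer supergroup} $Q(n)$, with Lie superalgebra $\qn$ and natural representation $\V=\C^{(n|n)}$. Its centralizer on $\V^{\ot r}$ was found by Sergeev \cite{Se2}. Its centralizer on $\V^{r,s}=\V^{\ot r}\ot(\V^*)^{\ot s}$ is a quotient of the walled Brauer-Clifford superalgebra of Jung and Kang \cite{JK}, which Benkart, Guay, Jung, Kang and Wilcox \cite{BGJKW} realized by bead diagrams and quantized. Up to parity, every finite-dimensional $Q(n)$-module is a subquotient of a sum of the spaces $\V^{r,s}$, and every indecomposable projective module is a summand of one of them. However, bead diagrams do not reveal the individual summands or the maps between them.

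The following is known about the category $\F_n$ of finite-dimensional $Q(n)$-modules. The irreducible characters were computed by Penkov and Serganova \cite{PS} and by Brundan \cite{Br}, and Serganova \cite{S} classified the blocks. Quivers with relations were found for $n=2$ by Mazorchuk and Miemietz \cite{MM}, and for $n=3$ by Grantcharov and Serganova \cite{GS}. For general $n$, the paper \cite{GS} treats the self-extensions of simple modules, and Gorelik \cite{Go} obtained partial results on the other extensions. The $\qn$-modules with half-integer weights, which do not lift to $Q(n)$, were described by Brundan and Davidson \cite{BD2} in terms of ordinary arc algebras. They form a highest weight category, whereas $\F_n$ does not. To our knowledge, no description of $\F_n$ has been given for any $n\geq 4$.

In this paper we describe $\F_n$ for every $n$. We first define the {\it queer arc superalgebra} $\msA_\ell$ (Definition \ref{def:A}). Its diagrams are drawn next to a wall, and consist of circles, lines, and intervals with both ends on the wall. A circle contributes $\C[x]/(x^2)$, as in \cite{Kh}, and an interval contributes an exterior algebra on one odd generator. Products are computed by five surgery rules.

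Our main result (Theorem \ref{th:main}) says that the endomorphism superalgebra of a minimal projective generator of a block of atypicality $\ell$ is $\msA_\ell$ if $n-\ell$ is even, and $\msA_\ell\ot\msC_1$ if $n-\ell$ is odd. Here $\msC_1$ is the Clifford superalgebra on one generator. In particular, $\F_n$ has a positive grading. For the proof we shift all weights by a formal parameter, which makes the category generically semisimple. We establish a Schur-Weyl duality between deformed projective modules and the affine Sergeev superalgebra (Theorem \ref{th:full}). The key observation is that the seminormal form of this action, suitably normalized, consists of saddle moves on planar diagrams (Proposition \ref{prop:local}).

Several ideas are borrowed. The plan of generating all projective modules from a single typical one is that of \cite{BS1}. Semisimple deformations and seminormal forms were used to study gradings by Hu and Mathas \cite{HM}; see \cite{LS} for the Hecke-Clifford setting. Our description of surgery by colorings follows Lee's deformation of Khovanov homology \cite{Le}, and theories with both circles and intervals were considered by Lauda and Pfeiffer \cite{LP}. We use Brundan's character formula to match our diagrams with highest weights.

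The last section applies the main theorem to compute the Ext-quiver of $\F_n$ (Theorem \ref{th:ext}).

\vskip3mm
\section{The category $\F_n$ and its cup diagrams}

All modules are $\Z_2$-graded, $\Hom$ includes maps of both parities, $\Pi$ is the parity change, and tensor products obey the sign rule. We write $\msC_k$ for the Clifford superalgebra on $k$ odd generators. It is a simple superalgebra, $\msC_k\ot\msC_l\cong\msC_{k+l}$, and $\msC_2\cong\End(\C^{(1|1)})$. Let $\bar n\in\{0,1\}$ be the parity of $n$.

The Lie superalgebra $\g=\qn$ consists of the matrices $\left(\begin{smallmatrix}A&B\\B&A\end{smallmatrix}\right)$ acting on $\V$, and its even part is $\g_0=\mathfrak{gl}(n)$. The objects of $\F_n$ are the finite-dimensional weight modules for $\g$ with weights in $\Z^n$. We recall some results of Penkov \cite{Pe} and Sergeev \cite{Se1}; see also \cite[Chap.~2]{CW}. They hold over any algebraically closed field of characteristic zero.

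\begin{theorem}\label{th:known}\hfill
\begin{itemize}
\item[(i)] The simple module $L(\lambda)$ of highest weight $\lambda$ is finite-dimensional if and only if $\lambda$ is {\it dominant}: $\lambda_i-\lambda_{i+1}\in\Z_{\geq0}$ for all $i$, and $\lambda_i=\lambda_{i+1}$ only if $\lambda_i=0$.
\item[(ii)] Two highest weights give the same central character if and only if they have the same entries after all zeros and all pairs $\{u,-u\}$ are removed.
\item[(iii)] If $\lambda$ is dominant and $\lambda_i+\lambda_j\neq0$ for all $i\leq j$, then $\End(L(\lambda))\cong\msC_{\bar n}$, and the character of $L(\lambda)$ is $2^{\lceil n/2\rceil}\mathsf p_\lambda$, where
\[
\mathsf p_\lambda=\prod_{\alpha>0}\frac{1+e^{-\alpha}}{1-e^{-\alpha}}\ \sum_{w\in\Sigma_n}\mathrm{sgn}(w)\,e^{w\lambda}
\]
and $\alpha$ runs over the positive roots of $\mathfrak{gl}(n)$.
\end{itemize}
\end{theorem}

Let $P(\lambda)$ denote the projective cover of $L(\lambda)$ in $\F_n$. Both modules are determined by $\lambda$ up to parity.

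\begin{lemma}\label{lem:basic}\hfill
\begin{itemize}
\item[(i)] For $\lambda$ as in Theorem \ref{th:known}(iii), every finite-dimensional weight module with the generalized central character of $L(\lambda)$ is semisimple.
\item[(ii)] If $f:P\to P'$ is a nonzero homogeneous map between projective objects of $\F_n$, then $gf\neq0$ for some $g:P'\to P$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) All composition factors have highest weight $\lambda$, so the module is generated by its $\lambda$-weight space. That space is a module over a nondegenerate Clifford superalgebra, hence is semisimple. Each simple summand generates a submodule with a single composition factor.

(ii) The top exterior power of $\g_1$ is a trivial $\g_0$-module, so induction and coinduction from $\g_0$ agree up to parity \cite{BF}. Thus projective objects are injective. Let $L$ and $L'$ be the head and the socle of an indecomposable projective object. Counting its occurrences in the module induced from a simple $\g_0$-module $Y$, we get $[L:Y]/\dim\End(L)=[L':Y]/\dim\End(L')$ for all $Y$. Hence $L\cong L'$ up to parity. A simple quotient of the image of $f$ therefore embeds in $P$, and the resulting map from the image of $f$ to $P$ extends to $P'$.
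\end{proof}

We place {\it vertices} $1,2,3,\dots$ on a horizontal axis, and call the vertical line through $0$ the {\it wall}. For a dominant $\lambda\in\Z^n$, we write $p\in\lambda$ if $p$ is an entry of $\lambda$. The {\it core} of $\lambda$ is the sequence $\beta$ with
\[
\beta_p=1+[\,p\in\lambda\,]-[\,-p\in\lambda\,]\in\{0,1,2\}\qquad(p\geq1),
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. A vertex $p$ is {\it free} if $\beta_p=1$, and the {\it atypicality} is $\ell=n-|\{p\mid\beta_p\neq1\}|$. By Theorem \ref{th:known}(ii), $\F_n$ is the direct sum of subcategories $\F_{n,\beta}$ indexed by cores, which we call {\it blocks}.

\begin{definition}\label{def:cup}
A {\it cup diagram} of rank $\ell$ is a family $a$ of disjoint arcs below the axis and to the right of the wall, taken up to isotopy, such that:
\begin{enumerate}
\item Each free vertex is an end of exactly one arc, and the other vertices are unused.
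\item Each arc is a {\it cup} joining two vertices, a {\it half-cup} joining a vertex to the wall, or a {\it ray} going down from a vertex to infinity.
\item Twice the number of cups, plus the number $z(a)$ of half-cups, equals $\ell$.
\end{enumerate}
A {\it coloring} assigns a sign $\pm1$ to each arc, so that every arc meeting the wall has color $+1$ and the $k$th ray from the left has color $(-1)^k$.
\end{definition}

We also regard a coloring as a function on the free vertices. All half-cups lie to the left of all rays, so a cup diagram of given rank is determined by its cups, and hence by its set of colorings.

To a dominant $\lambda$ we attach a cup diagram $\ul\lambda$ as follows. Take the free vertices $p\in\lambda$ in decreasing order, and join each by a cup to the nearest unused free vertex on its right. If $\lambda$ has $z$ zero entries, put half-cups on the first $z$ remaining free vertices, and rays on the rest. This is a bijection from the dominant weights with core $\beta$ to the cup diagrams of rank $\ell$; the inverse reads off the left ends of the cups.

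A weight $\mu\in\Z^n$ is {\it strict} if it is strictly decreasing. We identify it with its set of entries, and for each free vertex $p$ we put
\begin{equation}\label{eq:color}
\eps_p(\mu)=(-1)^{p+|\mu\cap(-p,p]|}=(-1)^{p+|\mu\cap[-p,p)|}.
\end{equation}
Note that $0\in\mu$ exactly when $\ell$ is odd. Consequently, if $p$ is the $k$th free vertex, then
\begin{equation}\label{eq:color2}
\eps_p(\mu)=(-1)^{\ell+k+[\,p\in\mu\,]}.
\end{equation}

\begin{theorem}[{\cite{Br}}]\label{th:Brundan}
For strict $\mu$, write $\mathsf p_\mu=\sum_\lambda d_{\mu\lambda}\,\mathrm{ch}\,L(\lambda)$. For fixed $\lambda$, the strict $\mu$ with $d_{\mu\lambda}\neq0$ have the same core as $\lambda$, and $\mu\mapsto\eps(\mu)$ maps them bijectively onto the colorings of $\ul\lambda$.
\end{theorem}

\begin{proof}
By the Main Theorem of \cite{Br}, these $\mu$ are the strict weights among those denoted $\mathtt R_\theta(\lambda)$ there. In our terms, they have the core of $\lambda$, and the free vertices that they contain are: one end of each cup of $\ul\lambda$, chosen arbitrarily, and the vertex of the $j$th half-cup from the left whenever $\ell+j$ is odd. Number the free vertices consecutively. The ends of a cup have numbers of opposite parity, and the $j$th vertex not on a cup has a number of the parity of $j$. The claim now follows from \eqref{eq:color2}.
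\end{proof}

\vskip3mm
\section{The queer arc superalgebra $\msA_\ell$}

Vertices that are not free play no role in this section, so its constructions depend only on $\ell$. For $\eps=\pm1$ we let $\sqrt\eps$ be $1$ or $\sqrt{-1}$, respectively.

\begin{definition}
A {\it closed diagram} is a family $D$ of disjoint curves to the right of the wall, taken up to isotopy, all but finitely many of which are vertical lines through vertices. Each curve is a circle or has two ends. Each end is a {\it wall point}, a {\it lower ray} or an {\it upper ray}. Colorings are defined as in Definition \ref{def:cup}, with the lower and the upper rays numbered separately. We call $D$ {\it admissible} if it has a coloring.
\end{definition}

For cup diagrams $a,b$ of rank $\ell$, let $a\bar b$ be the closed diagram obtained by placing the mirror image $\bar b$ on top of $a$. Here is an example with $\ell=7$.
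\[
\begin{tikzpicture}[scale=.75]
\draw[dashed] (0,-1.6)--(0,1.6);
\foreach \p in {1,...,9} \fill (\p,0) circle (2pt);
\draw (1,0) to[out=-90,in=0] (0,-.45);
\draw (2,0) to[out=-90,in=0] (0,-.85);
\draw (3,0) to[out=-90,in=0] (0,-1.25);
\draw (3,0) to[out=90,in=0] (0,1.25);
\draw (1,0) arc (180:0:.5);
\draw (4.5,0) circle (.5);
\draw (6,1.6)--(6,0) arc (180:360:.5) arc (180:0:.5)--(8,-1.6);
\draw (9,-1.6)--(9,1.6);
\node at (10,0) {$\cdots$};
\end{tikzpicture}
\]

\begin{lemma}\label{lem:admissible}
A closed diagram is admissible if and only if each of its curves is a circle, an {\it interval} with both ends on the wall, or a {\it line} joining the $k$th lower ray to the $k$th upper ray for some $k$.
\end{lemma}

\begin{proof}
Suppose there is a coloring. If two lower rays were joined, then two consecutive ones would be, but these have different colors. Given this, if a lower ray were joined to the wall, then the first one would be, but it has color $-1$. The same holds for upper rays. The converse is clear.
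\end{proof}

A {\it wall module} for $D$ is a finite-dimensional superspace $W$ with anticommuting odd operators $\gamma_p$, one for each wall point $p$, whose squares are $1,-1,1,-1,\dots$ from bottom to top. Let $\msS(D,W)$ be the space of functions from the colorings of $D$ to $W$.

For admissible $D$ we grade this space as follows. An interval $I$ encloses an even number of wall points, so its ends $p,q$ may be named so that $\gamma_p^2=1$ and $\gamma_q^2=-1$. Write
\[
\gamma_p=\xi_I+\partial_I,\qquad\gamma_q=\xi_I-\partial_I,
\]
and set $\xi_p=\xi_q=\xi_I$. Then $\xi_I^2=\partial_I^2=0$ and $\xi_I\partial_I+\partial_I\xi_I=1$. Hence $W$ is freely generated, over the exterior algebra on the $\xi_I$, by the {\it vacuum space} $W^0=\bigcap_I\ker\partial_I$. For a circle $C$, we identify the functions of its color $\eps$ with $\C[x_C]/(x_C^2)$ by the linear map $1/\sqrt\eps\mapsto1$, $\sqrt\eps\mapsto x_C$. In this way
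\begin{equation}\label{eq:S}
\msS(D,W)=\msR(D)\ot W^0,\qquad
\msR(D)=\bigotimes_{C}\C[x_C]/(x_C^2)\ot\bigotimes_I\Lambda(\xi_I).
\end{equation}
We declare that $\deg x_C=4$, $\deg\xi_I=2$, and
\[
\deg(1\ot w)=-2\,\#\{\text{circles}\}-\#\{\text{intervals}\}\qquad(w\in W^0),
\]
and we write $\msS^r(D,W)$ for the component of degree $r$. For a point $o$ of $D$, let $\eps_o$ be multiplication by the color at $o$. If $o$ lies on a circle $C$, then $\eps_o=x_C+\partial_C$, where $\partial_C$ sends $x_C$ to $1$ and $1$ to $0$, and we set $x_o=x_C$. Otherwise $\eps_o$ is a scalar, and we set $x_o=0$.

We need two kinds of moves $D\to D'$.

A {\it saddle} replaces two arcs in a disc by the other two disjoint arcs with the same ends. If a coloring of $D'$ gives both new arcs the same color $\eps$, then it induces a coloring of $D$. The saddle map $\msS(D,W)\to\msS(D',W)$ sends $f$ to the function whose value at such a coloring is $\sqrt\eps$ times the value of $f$ at the induced coloring, and whose other values are $0$.

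A {\it joining} connects the curves at two consecutive wall points $p,q$ and pulls the new arc off the wall. The quotient $W'=W/(\gamma_p-\gamma_q)W$ is a wall module for $D'$, and we write $[w]$ for the class of $w$. If a coloring of $D'$ gives the new arc color $+1$, then it induces a coloring of $D$. The joining map $\msS(D,W)\to\msS(D',W')$ sends $f$ to the function whose value at such a coloring is the class of the value of $f$ at the induced coloring, and whose other values are $0$.

\begin{lemma}\label{lem:moves}
A saddle map raises degrees by at most $2$, and a joining map by at most $1$. Call the component of exactly this degree the {\it leading term}. It is zero unless $D$ and $D'$ are admissible. In that case it commutes with the $x_o$ and with the $\xi_p$ for the wall points $p$ of $D'$, and it is determined by the following {\it surgery rules}, in which $w\in W^0$.
\begin{itemize}
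\item[(S1)] A saddle merges a circle with another curve: $1\ot w\mapsto1\ot w$.
\item[(S2)] A saddle splits off a circle: $1\ot w\mapsto\frac12(x_o+x_{o'})\ot w$, where $o,o'$ lie on the two new arcs.
\item[(S3)] A saddle involves two different intervals: $1\ot w\mapsto\frac12(\xi_p-\xi_q)\ot(\gamma_p-\gamma_q)w$, where $p,q$ are their ends with $\gamma_p^2=\gamma_q^2=1$.
\item[(J1)] Two different intervals are joined: $1\ot w\mapsto1\ot[w]$.
\item[(J2)] An interval $I$ is closed up to a circle $C$: $1\ot w\mapsto0$ and $\xi_I\ot w\mapsto\frac12x_C\ot[\xi_Iw]$.
\end{itemize}
The maps of vacuum spaces in these rules are bijective.
\end{lemma}

\begin{proof}
A saddle whose two arcs lie on one curve splits off a circle, because the curve separates the half-plane. By Lemma \ref{lem:admissible}, a saddle between a line and an interval or another line destroys admissibility. So the list of cases is complete.

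The maps commute with the $\eps_o$ and with the $\gamma_p$ at the surviving wall points. These operators raise degrees by at most $4$ and $2$, with leading terms $x_o$ and $\xi_p$. Applying them, at most once for each circle and each interval, to the vectors listed in the rules produces all monomials in \eqref{eq:S}. It therefore suffices to compute the images of those vectors.

In (S1) the factor $\sqrt\eps$ cancels the factor $1/\sqrt\eps$ of the lost circle. In (S2) the exact image is $\frac12(\eps_o+\eps_{o'})(1\ot w)$. In (S3) put $u=\gamma_p-\gamma_q$. Then $u^2=2$, $\gamma_pu=-u\gamma_q$, $\gamma_qu=-u\gamma_p$, and $u$ anticommutes with the other wall operators. So $u$ maps the vacuum space of $D$ onto that of $D'$, and $w=\frac12u(uw)$ gives the rule. In (J1), $[W^0]$ lies in the vacuum space of $W'$ and generates $W'$ under the surviving wall operators, so it equals that vacuum space. Since $\dim W'=\frac12\dim W$, the two vacuum spaces have equal dimension. In (J2) we have $W=\ker\partial_I\oplus\xi_I\ker\partial_I$ and $W'=W/\ker\partial_I$. The exact images of the two vectors are $0$ and $\frac12(1+x_C)\ot[\xi_Iw]$. In each case the degree is as stated.
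\end{proof}

Choose anticommuting generators $g_1,\dots,g_\ell$ of $\msC_\ell$ with $g_k^2=(-1)^{k-1}$. For cup diagrams $a,b$ of rank $\ell$, put
\begin{equation}\label{eq:ea}
e_a=\prod_{k=z(a)+1,\,z(a)+3,\,\dots,\,\ell-1}\tfrac12(1+g_k^{-1}g_{k+1}),\qquad\msC_{ab}=e_a\msC_\ell e_b.
\end{equation}
The element $e_a$ is an even idempotent, $\msC_{aa}$ is the Clifford superalgebra on $g_1,\dots,g_{z(a)}$, and $\dim\msC_{ab}=2^{(z(a)+z(b))/2}$. Let the $k$th wall point of $a$ from the bottom act on $\msC_{ab}$ by $w\mapsto g_kw$, and let the $k$th wall point of $\bar b$ from the top act by $w\mapsto(-1)^{|w|}wg_k$. This makes $\msC_{ab}$ a wall module for $a\bar b$. If $a\bar b$ is admissible, the vacuum space is one-dimensional. We choose a vector $w_{ab}$ spanning it, with $w_{aa}=e_a$.

Let $\msS_\ell=\bigoplus_{a,b}\msS(a\bar b,\msC_{ab})$, with all degrees increased by $\ell$. A coloring of $a\bar b$ is a function on the vertices that colors both $a$ and $b$. We extend the elements of $\msS_\ell$ by zero to all functions $\eps$ from the vertices to $\{\pm1\}$. For $f\in\msS(a\bar b,\msC_{ab})$ and $g\in\msS(b\bar c,\msC_{bc})$, define $f*g\in\msS(a\bar c,\msC_{ac})$ by
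\begin{equation}\label{eq:star}
(f*g)(\eps)=\nu_b(\eps)f(\eps)g(\eps),\qquad\nu_b(\eps)=\prod_{\text{cups $C$ of }b}\sqrt{\eps(C)}.
\end{equation}
Products with unequal middle diagrams are zero. This product is visibly associative, and the elements $1_a=1\ot e_a$ are local units.

\begin{proposition}\label{prop:filtered}
If $f,g\in\msS_\ell$ have degrees $r$ and $r'$, then $f*g$ has no component of degree greater than $r+r'$. Its component of degree $r+r'$ is computed by the surgery rules.
\end{proposition}

\begin{proof}
We may assume that $a\bar b$ and $b\bar c$ are admissible. Place $b\bar c$ on top of $a\bar b$ and connect the rays of $b$ to those of $\bar b$. The resulting diagram $D$ has the wall module $W=\msC_{ab}\ot\msC_{bc}$, and $f\ot g\in\msS^{r+r'-2\ell}(D,W)$. Working from the outermost arcs inwards, apply a saddle to each cup of $b$ and its mirror image, and a joining to each half-cup of $b$ and its mirror image. The final diagram is $a\bar c$. The final wall module is $\msC_{ab}\ot_{\msC_{bb}}\msC_{bc}$, which multiplication identifies with $\msC_{ac}$ because $\msC_\ell$ is simple. By \eqref{eq:star}, the composite of the moves sends $f\ot g$ to $f*g$. By Lemma \ref{lem:moves}, it raises degrees by at most $\ell$.
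\end{proof}

\begin{definition}\label{def:A}
The {\it queer arc superalgebra} $\msA_\ell$ is the graded superspace $\msS_\ell$, with the product of elements $f,g$ of degrees $r,r'$ defined as the component of degree $r+r'$ in $f*g$.
\end{definition}

Thus $\msA_\ell$ is the associated graded superalgebra of $(\msS_\ell,*)$, and so it is associative. The space $1_a\msA_\ell1_b$ is zero unless $a\bar b$ is admissible. In that case it has a basis consisting of the diagram $a\bar b$ with at most one $x$ on each circle and at most one $\xi$ on each interval. We write $\phi_{ab}=1\ot w_{ab}$ for the undecorated diagram. If $|C|$ is the number of vertices on a curve $C$ of $a\bar b$, then
\begin{equation}\label{eq:deg}
\deg\phi_{ab}=\sum_{\text{circles}}(|C|-2)+\sum_{\text{other curves}}(|C|-1).
\end{equation}
Hence $\msA_\ell$ is positively graded, and its degree zero part is spanned by the $1_a$. Also, $1_a\msA_\ell1_a\cong\msR(a\bar a)$ as superalgebras.

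\begin{example}\label{ex:small}
We have $\msA_0=\C$ and $\msA_1=\Lambda(\xi)$. For $\ell=2$, let $0$ denote the diagram with two half-cups, and let $k\geq1$ denote the diagram with the cup $(k,k+1)$. The admissible pairs are those with $|k-l|\leq1$. Writing $\sim$ for equality up to a nonzero scalar, we find
\[
\phi_{01}\phi_{10}\sim\xi_1-\xi_2,\qquad\phi_{10}\phi_{01}=0,\qquad\phi_{10}\,\xi_1\,\phi_{01}\sim x\sim\phi_{12}\phi_{21},
\]
and $\phi_{k,k-1}\phi_{k-1,k}\sim x\sim\phi_{k,k+1}\phi_{k+1,k}$ for $k\geq2$.
\end{example}

\vskip3mm
\section{The deformed category and the affine Sergeev superalgebra}

Let $R=\C[[v]]$ and $t=v^4$, and let $\K$ be an algebraic closure of the fraction field of $R$. For $\mu\in\Z^n$, put $\mu+t=(\mu_1+t,\dots,\mu_n+t)$. Let $\Fh$ be the category of weight modules for $R\ot\g$ that are free of finite rank over $R$ and whose weights have the form $\mu+t$. An object $X$ gives modules $X_\C=X/vX\in\F_n$ and $X_\K=\K\ot_RX$.

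After twisting by $-t$ times the trace, an object of $\Fh$ is a finite sum of simple rational $\g_0$-modules tensored with $R$. We call an object {\it projective} if it is a summand of a module induced from such a twisted $\g_0$-module. By Frobenius reciprocity, if $P$ is projective, then $\Hom(P,X)$ is a free $R$-module, and
\begin{equation}\label{eq:basechange}
\Hom(P,X)_\C=\Hom(P_\C,X_\C),\qquad\Hom(P,X)_\K=\Hom(P_\K,X_\K).
\end{equation}
Since idempotents lift over $R$, every projective object of $\F_n$ has the form $P_\C$. The functors $F=-\ot\V$ and $E=-\ot\V^*$ preserve projective objects, and $E$ is right adjoint to $F$.

By Theorem \ref{th:known} and Lemma \ref{lem:basic}(i), every $X_\K$ is a direct sum of modules $L(\mu+t)$ with $\mu$ strict. A {\it step} $\mu\to\mu'$ between strict weights increases one entry $\mu_r=j$ to $j+1$. We call $(r,j)$ its {\it box} and $j$ its {\it content}. Its {\it residue} is $j$ if $j\geq0$, and $-j-1$ if $j<0$. The character formula shows that, up to parity,
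\begin{equation}\label{eq:Pieri}
FL(\mu+t)\cong\bigoplus_{\mu\to\mu'}L(\mu'+t)^{\oplus2}.
\end{equation}

The next result is \cite[Thm.~7.4.1]{HKS} together with \cite[Lem.~3.2]{BD1}. We state it in terms of the odd Casimir operator $\omega$, which is the product of the Clifford generator and the polynomial generator used there, up to a scalar.

\begin{theorem}\label{th:Sergeev}
The functor $F$ has odd supernatural endomorphisms $\msc$ and $\omega$ with the following properties. On $F^dX=X\ot\V^{\ot d}$, let $\msc_k,\omega_k$ come from the $k$th application of $F$, and let $\mss_k$ be the flip of the $k$th and $(k+1)$st copies of $\V$.
\begin{itemize}
\item[(i)] The operators $\msc_1,\dots,\msc_d,\omega_1,\dots,\omega_d$ pairwise anticommute, $\mss_k$ commutes with $\msc_l$ and $\omega_l$ for $l\neq k,k+1$, and
\[
\msc_k^2=1,\qquad\mss_k\msc_k=\msc_{k+1}\mss_k,\qquad\mss_k\omega_k=\omega_{k+1}\mss_k+\msc_k-\msc_{k+1}.
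\]
\item[(ii)] The operator $y=-\omega^2$ acts by $(j+t)(j+t+1)$ on the summand of \eqref{eq:Pieri} given by a step of content $j$.
\end{itemize}
\end{theorem}

These eigenvalues are distinct for distinct $j$, and modulo $v$ they equal $i(i+1)$, where $i$ is the residue. So $F=\bigoplus_{i\geq0}F_i$ on $\Fh$, where $F_i$ collects the steps of residue $i$. On each object the projections are polynomials in $y$ over $R$. Let $E=\bigoplus_iE_i$ be the adjoint decomposition.

Consecutive steps have different contents, so with $y_k=-\omega_k^2$ we may define operators $\varphi_k$ on $F^dX_\K$ by
\begin{equation}\label{eq:phi}
\mss_k=\varphi_k+\frac{(\msc_k-\msc_{k+1})(\omega_k-\omega_{k+1})}{y_{k+1}-y_k}.
\end{equation}
The relations in Theorem \ref{th:Sergeev} show that moving $\varphi_k$ past $\msc_l$ or $\omega_l$ exchanges the indices $k$ and $k+1$, and that
\begin{equation}\label{eq:phisquare}
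\varphi_k^2=1-\frac{2(y_k+y_{k+1})}{(y_k-y_{k+1})^2}.
\end{equation}
For steps of contents $j$ and $j'$, the right-hand side is
\begin{equation}\label{eq:rho}
\rho(j,j')=\Big(1-\frac1{(j-j')^2}\Big)\Big(1-\frac1{(j+j'+1+2t)^2}\Big).
\end{equation}
The operators $\varphi_k(y_k-y_{k+1})$ are Nazarov's intertwiners, and they satisfy the braid relations \cite{Na}, \cite[Sec.~14.8]{Kl}.

\begin{remark}\label{rem:diagonal}
By \eqref{eq:phi}, the flip maps $F_iF_kX$ into $F_iF_kX+F_kF_iX$. If $i\neq k$, its component from $F_iF_kX$ to itself is the fraction in \eqref{eq:phi}. That component is a polynomial in $\msc_1,\msc_2,\omega_1,\omega_2$ over $R$, since $y_2-y_1$ then has unit determinant.
\end{remark}

Fix $N\geq n$, and let
\[
\tI=\{0,1,\dots,N-1\},\qquad\mu^0=\{-N,-N+1,\dots,-N+n-1\}.
\]
By Lemma \ref{lem:basic}(i), $L(\mu^0)$ is projective, so it lifts to a projective $M\in\Fh$. We have $M_\K\cong L(\mu^0+t)$ by comparing characters, and $\End(M)\cong R\ot\msC_{\bar n}$ by \eqref{eq:basechange}. The only step ending at $\mu^0$ has residue $N$, so $E_iM=0$ for all $i\in\tI$. For a word $\bi=i_1\cdots i_d\in\tI^d$, put
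\[
P_\bi=F_{i_d}\cdots F_{i_1}M,\qquad P^d=\bigoplus_{\bi\in\tI^d}P_\bi.
\]
Let $\msH_d\subseteq\End(P^d)$ be the $R$-subalgebra generated by $\End(M)$ and all $\msc_k,\omega_k,\mss_k$. It contains the projections onto the $P_\bi$. The proof of the following duality adapts the usual argument for highest weight categorifications \cite{Ro}.

\begin{theorem}\label{th:full}
$\End(P^d)=\msH_d$.
\end{theorem}

\begin{proof}
Let $X,Y\in\Fh$, let $i,j\in\tI$, and let $f:F_iX\to F_jY$. Viewed as a map $X\ot\V\to Y\ot\V$, it corresponds to a map $g:X\to Y\ot\V^*\ot\V=FEY$, with $f=F(\mathrm{ev})\circ\mss\circ F(g)$. The evaluation vanishes on $F_kE_lY$ for $k\neq l$. So $f$ is the sum over $k,l\geq0$ of composites
\begin{equation}\label{eq:composite}
F_iX\xrightarrow{F_i(g_{kl})}F_iF_kE_lY\xrightarrow{\ \mss\ }F_jF_lE_lY\xrightarrow{F_j(\mathrm{ev})}F_jY.
\end{equation}
Suppose that $k,l$ are not both in $\tI$. By Remark \ref{rem:diagonal}, the middle map is zero unless $i=j\neq k=l$, and then it is a polynomial in the $\msc$'s and $\omega$'s. By naturality, we conclude:
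\begin{itemize}
\item[$(*)$] $f$ is a sum of maps \eqref{eq:composite} with $k,l\in\tI$, and of maps $u\circ F_i(h)$ with $h:X\to Y$ and $u$ a polynomial in $\msc,\omega$.
\end{itemize}

Let $\mathcal P_d$ consist of the summands of sums of copies of $P^d$ and $\Pi P^d$, with $\mathcal P_{-1}=0$. We claim that $E_i\mathcal P_d\subseteq\mathcal P_{d-1}$ for $i\in\tI$. This holds for $d=0$. For $d>0$, take $Y\in\mathcal P_{d-1}$ and $X=E_iF_jY$, and apply $(*)$ to the counit $F_iX\to F_jY$. By adjunction, the identity of $X$ is a sum of maps that factor through $Y$ or through some $F_kE_lY$ with $k,l\in\tI$. These objects lie in $\mathcal P_{d-1}$ by induction, and hence so does $X$.

We now prove the theorem by induction on $d$, applying $(*)$ with $X=Y=P^{d-1}$. The maps $u\circ F_i(h)$ lie in $\msH_d$. Since $E_lY\in\mathcal P_{d-2}$ and $\mss$ is natural, the map \eqref{eq:composite} is a sum of maps $F_j(h')\circ\mss_{d-1}\circ F_i(h'')$ with $h',h''\in\End(P^{d-1})$. These also lie in $\msH_d$.
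\end{proof}

A {\it path} $T$ is a sequence of $d$ steps starting at $\mu^0$, with residues in $\tI$. Its {\it shape} is its last weight. The paths of shape $\mu$ are the standard tableaux on the Young diagram $\mu-\mu^0$. Steps $k$ and $k+1$ can be interchanged exactly when their contents differ by more than $1$; we then say that $T$ is {\it $k$-movable} and write $s_kT$ for the new path. We have $P^d_\K=\bigoplus_TP_T$, where $P_T$ is a joint eigenspace of the $y_k$, and is a sum of $2^d$ copies of $L(\mu+t)$ up to parity.

Let $U=\C^{(1|1)}$, with anticommuting odd operators $\msc,\psi$ such that $\msc^2=1$ and $\psi^2=-1$. The operators $\msc_k,\psi_k$ generate $\End(U^{\ot d})$. The flip of the $k$th and $(k+1)$st factors of $U^{\ot d}$ is
\begin{equation}\label{eq:pi}
\pi_k=\tfrac\eta2(\msc_k-\msc_{k+1})(\psi_k-\psi_{k+1})
\end{equation}
for a fixed sign $\eta$, since both sides are even involutions inducing the same automorphism of $\End(U^{\ot d})$. Let $\alpha_j\in R$ be the square root of $(j+t)(j+t+1)$ with positive constant term if $j\neq0,-1$, and let
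\[
\alpha_0=v^2\sqrt{1+t},\qquad\alpha_{-1}=\sqrt{-1}\,v^2\sqrt{1-t}.
\]

\begin{proposition}\label{prop:seminormal}
For each unordered pair of boxes $B,B'$ whose contents $j,j'$ differ by more than $1$, choose a square root $\zeta(B,B')$ of $\rho(j,j')$. There are simple modules $L_\mu$ of highest weight $\mu+t$, and isomorphisms $P_T\cong L_\mu\ot U^{\ot d}$ for the paths $T$ of shape $\mu$, under which:
\begin{itemize}
\item[(i)] $\msC_{\bar n}\subseteq\End(M)$ acts on the factor $L_\mu$ and spans $\End(L_\mu)$.
\item[(ii)] $\msc_k$ acts as $\msc_k$, and $\omega_k$ acts as $\alpha_j\psi_k$, where $j$ is the content of step $k$.
\item[(iii)] If $T$ is $k$-movable, then $\varphi_k:P_T\to P_{s_kT}$ is $\zeta(B,B')\pi_k$, where $B,B'$ are the boxes of steps $k,k+1$. Otherwise $\varphi_kP_T=0$.
\end{itemize}
\end{proposition}

\begin{proof}
If $T$ is not $k$-movable, then no path has the contents of $T$ with the $k$th and $(k+1)$st interchanged, so $\varphi_kP_T=0$. If it is, put $\sigma_k=\varphi_k/\zeta(B,B')$ on $P_T$. Then $\sigma_k^2=1$. The $\sigma_k$ satisfy the braid relations wherever these are defined, because the two sides of such a relation interchange the same pairs of boxes.

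Fix a path $T_0$ of shape $\mu$. On $P_{T_0}$, the operators $\msc_k$ and $\omega_k/\alpha_j$ give an action of $\End(U^{\ot d})$ that supercommutes with $\g$ and $\msC_{\bar n}$. So $P_{T_0}\cong L_\mu\ot U^{\ot d}$, and $L_\mu$ is simple because $P_{T_0}$ has length $2^d$. Statement (i) follows from Theorem \ref{th:known}(iii) and the simplicity of $\msC_{\bar n}$.

Let $T=wT_0$ be another path of shape $\mu$, with $w\in\Sigma_d$. A reduced expression for $w$ interchanges only those pairs of boxes that $T_0$ and $T$ put in different orders, so it passes through paths. It gives an isomorphism $\sigma_w:P_{T_0}\to P_T$ that does not depend on the expression. Identify $P_T$ with $L_\mu\ot U^{\ot d}$ by $\sigma_w^{-1}$ followed by the permutation $w$ of the factors. Then each $\sigma_k$ becomes $\pi_k$, and (ii) holds for all $T$.
\end{proof}

\vskip3mm
\section{The diagram of a word}

A step of residue $i\geq1$ lowers $\beta_i$ by $1$ and raises $\beta_{i+1}$ by $1$, and a step of residue $0$ raises $\beta_1$ by $1$. Starting from the core of $\mu^0$, a word $\bi$ thus determines a sequence of $d+1$ cores. We call $\bi$ {\it valid} if all their entries lie in $\{0,1,2\}$. If $\bi$ is not valid, then $P_\bi=0$.

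\begin{definition}
For a valid word $\bi$, the diagram $D_\bi$ is drawn as follows.
\begin{enumerate}
\item Draw the free vertices of the $d+1$ cores in rows, from bottom to top, and attach lower rays to the bottom row.
\item If $i_k=i\geq1$, then each of the vertices $i,i+1$ is free in exactly one of the rows $k-1,k$. Join these two points by an arc. If $i_k=0$, then vertex $1$ is free in exactly one of these rows; join it to the wall. In both cases we call this the {\it $k$th arc}.
\item Join the other free vertices of rows $k-1$ and $k$ vertically.
\end{enumerate}
Colorings of $D_\bi$ are defined as before, with no condition at the top row. We write $\eps^{(k)}$ for the color of the $k$th arc.
\end{definition}

For a strict weight $\mu$ and $i\geq0$, put $\delta_i(\mu)=(-1)^{i+|\mu\cap[-i,i]|}$. This sign depends only on the core of $\mu$.

\begin{lemma}\label{lem:paths}
Coloring each row by \eqref{eq:color} gives a bijection from the paths with residue word $\bi$ to the colorings of $D_\bi$. If step $k$ starts at $\mu$ and has residue $i$, then its content is $i$ if $\eps^{(k)}=-\delta_i(\mu)$, and it is $-i-1$ if $\eps^{(k)}=\delta_i(\mu)$.
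\end{lemma}

\begin{proof}
By \eqref{eq:color2}, the weight $\mu^0$ colors the $k$th lower ray by $(-1)^k$. A step of residue $i$ does not change $\eps_p$ for $p\neq i,i+1$. Suppose that $m$ of the unmoved entries lie in $[-i,i]$. The two formulas in \eqref{eq:color} show that each vertex on the new arc has color $(-1)^{i+m}$, and this is $+1$ when $i=0$. So a path gives a coloring, and the last assertion holds. In particular, the coloring determines the path.

It remains to see that the number of steps of residue $i$ from $\mu$ equals the number of ways to extend the colors $\eps(\mu)$ to the next layer. If $(\beta_i,\beta_{i+1})=(2,0)$, both numbers are $2$. If it is $(1,0)$ or $(2,1)$, both are $1$. If it is $(1,1)$, there is one step when exactly one of $i,i+1$ lies in $\mu$, that is, when $\eps_i(\mu)=\eps_{i+1}(\mu)$, and there is none otherwise. For $i=0$ and $\beta_1=0$, both numbers are $1$. For $i=0$ and $\beta_1=1$, there is one step when exactly one of $0,1$ lies in $\mu$, that is, when $\eps_1(\mu)=1$, and there is none otherwise.
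\end{proof}

A vector of $(P_\bi)_\K$ is now a function on the colorings of $D_\bi$, with values in $L_\mu\ot U^{\ot d}$, where $\mu$ is read from the top row. The steps of residue $0$ have contents $-1,0,-1,0,\dots$ in this order. To the wall point on the arc of such a step $k$ we attach the operator $\gamma^{(k)}=\sqrt{-1}\,\psi_k$ if the content is $-1$, and $\gamma^{(k)}=\psi_k$ if it is $0$. These operators anticommute, and their squares are $1,-1,1,\dots$ from the bottom. Saddle maps, and the operators $x_C,\partial_C,\xi_I,\partial_I$ of circles and intervals in $D_\bi$, act on such functions by the formulas of Section 2.

\begin{proposition}\label{prop:local}
The roots $\zeta(B,B')$ can be chosen so that the following hold on $(P_\bi)_\K$ for every valid word $\bi$.
\begin{itemize}
\item[(i)] If $i_k=0$, then $\omega_k\in R^\times v^2\gamma^{(k)}$. If $i_k=i\geq1$, then $y_k=i(i+1)+t^2\pm(2i+1)\,t\eps^{(k)}$ with a sign that depends only on $\bi$ and $k$, and $\omega_k=f\psi_k$ for a unit $f$ of $R[t\eps^{(k)}]$.
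\item[(ii)] If $|i_k-i_{k+1}|>1$, then $D_{s_k\bi}$ is isotopic to $D_\bi$, and $\varphi_k=\pi_kf$ with $f\in R[t\eps^{(k)},t\eps^{(k+1)}]$.
\item[(iii)] If $|i_k-i_{k+1}|=1$ and $s_k\bi$ is valid, then $D_{s_k\bi}$ is obtained from $D_\bi$ by a saddle, and $\varphi_k=v^2\pi_k\circ\mathrm{saddle}\circ f$ with $f\in R[t\eps^{(k)}]$. If $s_k\bi$ is not valid, then $\varphi_k=0$.
\item[(iv)] If $i_k=i_{k+1}\geq1$, then arcs $k,k+1$ form a circle $C$, and
\[
\mss_k=\pi_k(r\,\partial_C+r'x_C)+r''(\msc_k-\msc_{k+1})(\psi_k+\psi_{k+1})
\]
with $r\in t^{-1}R^\times$, $r'\in tR$ and $r''\in R$.
\item[(v)] If $i_k=i_{k+1}=0$, then arcs $k,k+1$ form an interval $I$, and
\[
\mss_k=(\msc_k-\msc_{k+1})(r\,\partial_I+r'\xi_I)
\]
with $r\in v^{-2}R^\times$ and $r'\in v^2R$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mu$ be the weight before step $k$, and let $\beta$ be its core. The choices of $\zeta$ made in (ii), (iii) and (iv) concern disjoint sets of pairs of boxes.

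(i) This follows from Lemma \ref{lem:paths}, since $\alpha_i\equiv\alpha_{-i-1}\not\equiv0$ modulo $t$ for $i\geq1$.

(ii) Every path is $k$-movable. The right-hand side of \eqref{eq:phisquare} lies in the complete local ring $R[t\eps^{(k)},t\eps^{(k+1)}]$, and by \eqref{eq:rho} its image in the residue field is a positive real number. Let $f$ be its square root with positive image. This amounts to choosing $\zeta(B,B')$ with positive constant term.

(iii) Let the residues be $i$ and $i+1$, and put $\delta=\delta_i(\mu)$. If both orders are valid, then $\beta_{i+1}=1$. The two arcs then have four ends: one on the left (vertex $i$ or the wall), one on the right (vertex $i+2$), and vertex $i+1$ in rows $k-1$ and $k+1$. The two orders give the two planar ways of pairing these ends, so the diagrams differ by a saddle. By Lemma \ref{lem:paths}, a path is $k$-movable exactly when the four ends have a common color $\eps$, and interchanging the steps then matches the colorings as the saddle does.

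In that case either $i+1\notin\mu$, $\eps=-\delta$, and the contents are $i$ and $-i-2$; or $i+1\in\mu$, $\eps=\delta$, and the contents are $i+1$ and $-i-1$. Either way, \eqref{eq:rho} gives
\[
\rho=\big(1-(2i+2)^{-2}\big)\big(1-(1+2\delta\eps t)^{-2}\big)=\delta\eps t\;G_i(\delta\eps t)^2
\]
for a fixed power series $G_i$ over $\C$. If the boxes lie in rows $m<m'$, then $|\mu\cap[-i,i]|$ is $m'-m$ in the first case and $m'-m-1$ in the second. So $\delta$ and $\eps$ are determined by the two boxes, and we may choose
\[
\zeta(B,B')=v^2\sqrt\eps\,\sqrt\delta\;G_i(\delta\eps t).
\]
The factor $\sqrt\eps$ is that of the saddle map. Since $\delta$ is also determined by $\bi$, the factor $f=\sqrt\delta\,G_i(\delta t\eps^{(k)})$ lies in $R[t\eps^{(k)}]$.

(iv) Let $i=i_k$ and $\delta=\delta_i(\mu)$. Validity forces $(\beta_i,\beta_{i+1})=(2,0)$, so the two arcs form a circle, of color $\eps$ say. The contents are $i$ and $-i-1$ in some order. Interchanging the steps reverses $\eps$, and the reversal acts on functions of $\eps$ as $\sqrt{-1}\,(\partial_C-x_C)$. Put
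\[
u=\alpha_i+\alpha_{-i-1}\in R^\times,\qquad h=(\alpha_i-\alpha_{-i-1})^{-1}\in t^{-1}R^\times.
\]
By Lemma \ref{lem:paths}, $y_{k+1}-y_k=\delta\eps\,u/h$. Using \eqref{eq:pi}, we find that the fraction in \eqref{eq:phi} equals
\[
\eta\delta h\,\pi_k\,\eps-\tfrac1{2u}(\msc_k-\msc_{k+1})(\psi_k+\psi_{k+1}),
\]
and \eqref{eq:phisquare} gives $\rho=1-u^{-2}-h^2$. Thus $-\rho$ has a square root $h'\in h+tR$. As in (iii), the boxes determine $\delta$, so we may choose $\zeta(B,B')=-\sqrt{-1}\,\eta\delta h'$. Since $\eps=\partial_C+x_C$, the formula holds with $r=\eta\delta(h+h')$ and $r'=\eta\delta(h-h')$.

(v) Validity forces $\beta_1=0$, so the arcs form an interval. The contents are $-1$ and $0$, in an order determined by $\bi$. Hence $\varphi_k=0$, $y_{k+1}-y_k=\pm2t$, and
\[
\omega_k-\omega_{k+1}=\pm v^2\big(\sqrt{1-t}\,(\xi_I+\partial_I)-\sqrt{1+t}\,(\xi_I-\partial_I)\big).
\]
Substituting these in \eqref{eq:phi} gives the formula.
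\end{proof}

We call the circles and intervals in (iv) and (v) {\it small}.

\begin{corollary}\label{cor:operators}
The algebra $\End(P_\bi)$ contains $\msC_{\bar n}$, all $\msc_k$, the operators $\psi_k$ and $t\eps^{(k)}$ for $i_k\geq1$, and $v^2\gamma^{(k)}$ for $i_k=0$. It also contains the idempotents $\partial_Cx_C$ and $\partial_I\xi_I$ for each small circle $C$ and each small interval $I$.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{prop:local}(i). For a small circle, part (iv) and \eqref{eq:pi} then show that $\End(P_\bi)$ contains $r\partial_C+r'x_C$ and $t(\partial_C+x_C)$. So it contains $t^{-1}\partial_C$ and $tx_C$. For a small interval it contains $v^2\xi_I$, and by part (v) it contains $v^{-2}\partial_I$.
\end{proof}

\vskip3mm
\section{The endomorphism superalgebra of a projective generator}

Fix a core $\beta$ of atypicality $\ell$, and let $\kappa\in\{0,1\}$ be the parity of $n-\ell$. Take $N\geq n$ so large that all vertices $p>N$ are free. Let $\mathcal A_N$ be the finite set of cup diagrams of rank $\ell$ that have rays at all $p>N$, and put $\msA_\ell^N=\bigoplus_{a,b\in\mathcal A_N}1_a\msA_\ell1_b$.

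\begin{lemma}\label{lem:word}
For each $a\in\mathcal A_N$ there is a valid word $\bj(a)$ in the alphabet $\tI$, with final core $\beta$, such that $D_{\bj(a)}$ is isotopic to $a$ once its small circles and small intervals are erased.
\end{lemma}

\begin{proof}
We let $\beta$ vary, with $n$ and $N$ fixed, and use induction on $\sum_{p\leq N}p\beta_p$. In each of the following cases, where $1\leq i<N$, we pass to a simpler pair $(\beta,a)$ and append the indicated letters to its word.
\begin{enumerate}
\item If $\beta_i<\beta_{i+1}$, interchange the vertices $i$ and $i+1$. Append $i$ if $\beta_{i+1}-\beta_i=1$, and $ii$ otherwise.
\item If $\beta_1=2$, change it to $0$. Append $00$.
\item If $a$ has the cup $(i,i+1)$, remove it and set $(\beta_i,\beta_{i+1})=(2,0)$. Append $i$.
\item If $a$ has a half-cup at vertex $1$, remove it and set $\beta_1=0$. Append $0$.
\end{enumerate}
If no case applies, then $1\geq\beta_1\geq\dots\geq\beta_N$ and $a$ consists of rays. So $\beta$ is the core of $\mu^0$, and the empty word will do.
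\end{proof}

The final core determines how often each letter occurs in a word. So the words $\bj(a)$ have a common length $d$, and each contains the letter $0$ exactly $m=\ell+2\,|\{p\mid\beta_p=2\}|$ times. Let $Q_a$ be the summand of $P_{\bj(a)}$ cut out by the product of the commuting idempotents $\partial_Cx_C$ and $\partial_I\xi_I$ of Corollary \ref{cor:operators}. Put
\[
\msE=\msC_{\bar n}\ot\End(U^{\ot d})\cong\msC_{\bar n+2d},
\]
and let $\mse_a\in\msE$ be the product of the $\partial_I\xi_I$ alone. The idempotent $\partial_Cx_C$ projects onto the multiples of the function $1/\sqrt\eps$. Dropping these factors, we identify
\begin{equation}\label{eq:Q}
(Q_a)_\K=\bigoplus_\mu L_\mu\ot\mse_aU^{\ot d},
\end{equation}
where $\mu$ runs over the strict weights with core $\beta$ for which $\eps(\mu)$ is a coloring of $a$. Every coloring of $a$ occurs, by Lemma \ref{lem:paths}.

\begin{proposition}\label{prop:truncated}
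There is an isomorphism of superalgebras
\[
\bigoplus_{a,b\in\mathcal A_N}\Hom\big((Q_b)_\C,(Q_a)_\C\big)\cong\msA_\ell^N\ot\msC_{\bar n+2d-m}
\]
that takes the identity of $(Q_a)_\C$ to $1_a\ot1$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Fix $b\in\mathcal A_N$, and let $\bi$ be a valid word with final core $\beta$. The space $\msE\mse_b$ is a wall module for the closed diagram $D_\bi\bar b$. Here the wall points of $D_\bi$ act by left multiplication, and those of $\bar b$ act by $w\mapsto(-1)^{|w|}w\gamma$, where $\gamma$ is the corresponding wall operator of $D_{\bj(b)}$. By \eqref{eq:Q} and Proposition \ref{prop:seminormal}, a map $(Q_b)_\K\to(P_\bi)_\K$ is given by one element of $\K\ot\msE\mse_b$ for each coloring of $D_\bi\bar b$. Dividing this function by $\nu_b$, we identify
\[
\Hom(Q_b,P_\bi)_\K=\K\ot\msS(D_\bi\bar b,\msE\mse_b),
\]
and in the same way $\Hom(Q_b,Q_a)_\K=\K\ot\msS(a\bar b,\mse_a\msE\mse_b)$. Composition of maps between the $Q_a$ is then given by formula \eqref{eq:star}. Since $\nu_b$ depends only on the top row of $D_\bi$, the generators of $\msH_d$ still act by the formulas of Proposition \ref{prop:local}.

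Let $h(b)$ be twice the number of small circles, plus the number of small intervals, in $D_{\bj(b)}$. Define free $R$-modules
\[
\Lambda_\bi=\bigoplus_rRv^{r+\ell+h(b)}\ot\msS^r(D_\bi\bar b,\msE\mse_b),\qquad
\Lambda_{ab}=\bigoplus_rRv^{r+\ell}\ot\msS^r(a\bar b,\mse_a\msE\mse_b).
\]
Erasing the small curves of $D_{\bj(a)}$ raises degrees by $h(a)$. So the elements of $\Lambda_{\bj(a)}$ with image in $(Q_a)_\K$ form $v^{h(b)-h(a)}\Lambda_{ab}$.

{\bf Step 2.} We show that $\Lambda=\bigoplus_\bi\Lambda_\bi$ is stable under $\msH_d$. If a $\C$-linear operator raises degrees by at most $r$, then $v^r$ times that operator preserves $\Lambda$. The elements of $\msC_{\bar n}$, the $\msc_k$, and the $\psi_k$ with $i_k\geq1$ supercommute with all wall operators, so they preserve degrees. So does $\pi_k$ in cases (ii)--(iv) of Proposition \ref{prop:local}, since it carries the wall operators for $\bi$ to those for $s_k\bi$, in order. Further,
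\[
t\eps^{(k)},\quad v^2\gamma^{(k)},\quad tx_C,\quad t^{-1}\partial_C,\quad v^2\xi_I,\quad v^{-2}\partial_I,\quad v^2\,\mathrm{saddle}
\]
all preserve the lattices, the last one by Lemma \ref{lem:moves}. By Proposition \ref{prop:local} and Remark \ref{rem:diagonal}, every generator of $\msH_d$ is a polynomial over $R$ in these operators.

The inclusion $Q_b\to P_{\bj(b)}$ is the element $1\ot\mse_b$, of degree $-\ell-h(b)$, so it lies in $\Lambda$. By Theorem \ref{th:full}, it generates $\Hom(Q_b,P^d)$ under $\msH_d$. Therefore
\begin{equation}\label{eq:inclusion}
\Hom(Q_b,Q_a)\subseteq v^{h(b)-h(a)}\Lambda_{ab}.
\end{equation}

{\bf Step 3.} We show that \eqref{eq:inclusion} is an equality. Suppose first that $a=b$. The vacuum space of $\mse_b\msE\mse_b$ is the subalgebra generated by $\msC_{\bar n}$, the $\msc_k$, and the $\psi_k$ belonging to nonzero letters of $\bj(b)$. The lattice $\Lambda_{bb}$ is spanned by the products of its elements with operators $t\eps^{(k)}$ on distinct cups of $b$ and $v^2\gamma^{(k)}$ on distinct half-cups. These lie in $\End(Q_b)$ by Corollary \ref{cor:operators}.

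In general, the two sides of \eqref{eq:inclusion} are free of the same rank. If they differ, there is a homogeneous $f\in\Hom(Q_b,Q_a)$ with $f_\C\neq0$ and $f\in v\Lambda$. By Lemma \ref{lem:basic}(ii) and \eqref{eq:basechange}, there is $g\in\Hom(Q_a,Q_b)$ with $(gf)_\C\neq0$. But $g$ preserves $\Lambda$, by Theorem \ref{th:full} and Step 2. So $gf\in v\Lambda_{bb}=v\,\End(Q_b)$, a contradiction.

{\bf Step 4.} The rescaling $f\mapsto v^{h(a)-h(b)}f$ respects composition, so $\bigoplus\Hom(Q_b,Q_a)\cong\bigoplus\Lambda_{ab}$. Modulo $v$, the right-hand side is $\bigoplus\msS(a\bar b,\mse_a\msE\mse_b)$ with the leading term of $*$ as its product. It remains to compare $\mse_a\msE\mse_b$ with $\msC_{ab}$.

For $1\leq k\leq m$, let $g_k\in\msE$ be $\sqrt{-1}\,\psi_k$ if $k$ is odd, and $\psi_k$ if $k$ is even. The ends of a small interval are consecutive wall points. So there is a permutation $\pi_a\in\msE$ of the factors of $U^{\ot d}$ that conjugates the wall operators of $a$ to $g_1,\dots,g_{z(a)}$ in order, and those of the small intervals to the pairs $\{g_k,g_{k+1}\}$ with $k=z(a)+1,z(a)+3,\dots,m-1$. Then $\pi_a\mse_a\pi_a^{-1}=e_ae'$, where $e_a$ is given by \eqref{eq:ea} and $e'$ is the analogous product over $k=\ell+1,\ell+3,\dots,m-1$. We have $e'\msE e'\cong\msC_\ell\ot\msC_{\bar n+2d-m}$. Hence the maps $w\mapsto\pi_aw\pi_b^{-1}$ identify $\mse_a\msE\mse_b$ with $\msC_{ab}\ot\msC_{\bar n+2d-m}$, compatibly with products and with the wall operators.
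\end{proof}

We can now describe the blocks of $\F_n$. A module $X$ over $\msA_\ell$ is required to satisfy $X=\bigoplus_aX1_a$.

\begin{theorem}\label{th:main}
Let $\F_{n,\beta}$ be a block of atypicality $\ell$, and let $\kappa\in\{0,1\}$ be the parity of $n-\ell$. For a suitable choice of the parities of the $P(\lambda)$, there is an isomorphism of superalgebras
\[
\bigoplus_{\lambda,\mu}\Hom_{\qn}\big(P(\mu),P(\lambda)\big)\cong\msA_\ell\ot\msC_\kappa
\]
that takes the identity of $P(\lambda)$ to $1_{\ul\lambda}\ot1$. Here $\lambda$ and $\mu$ run over the dominant weights with core $\beta$. Consequently, $\F_{n,\beta}$ is equivalent, as a supercategory, to the category of finite-dimensional right modules over $\msA_\ell\ot\msC_\kappa$.
\end{theorem}

\begin{proof}
Since $m\equiv\ell$ modulo $2$, the Clifford factor in Proposition \ref{prop:truncated} is a matrix superalgebra over $\msC_\kappa$. So $(Q_a)_\C$ is, up to parity, a sum of copies of a projective module $P_a$, and
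\begin{equation}\label{eq:PN}
\bigoplus_{a,b\in\mathcal A_N}\Hom(P_b,P_a)\cong\msA_\ell^N\ot\msC_\kappa.
\end{equation}
The even part of $\End(P_a)$ is local, so $P_a\cong P(\lambda)$ up to parity for some $\lambda$.

We claim that $\ul\lambda=a$. Let $\mu$ be strict, and consider the object of $\Fh$ induced from the simple $\g_0$-module of highest weight $\mu+t$. Let $X$ be the submodule on which the center of $U(\g)$ acts by the central character of $L(\mu+t)$, whose values lie in $R$. Then $X_\K$ is a nonzero sum of copies of $L(\mu+t)$, so the character of $X_\C$ is a positive multiple of $\mathsf p_\mu$. By \eqref{eq:basechange}, $d_{\mu\lambda}\neq0$ if and only if $\Hom(Q_a,X)\neq0$, that is, if and only if $\mu$ occurs in \eqref{eq:Q}. By Theorem \ref{th:Brundan}, $\lambda$ has core $\beta$, and $\ul\lambda$ and $a$ have the same colorings. This proves the claim.

It remains to let $N$ tend to infinity. The module $P'_{\ul\lambda}=P(\lambda)\oplus\Pi P(\lambda)$ involves no choice of parity. Let $Z_N$ be the set of even algebra isomorphisms
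\[
\bigoplus_{a,b\in\mathcal A_N}\Hom(P'_b,P'_a)\longrightarrow\msA_\ell^N\ot\msC_\kappa\ot\msC_2
\]
that take the identity of each $P'_a$ to $1_a\ot1\ot1$. It is nonempty by \eqref{eq:PN}. It is a torsor under the linear algebraic group $G_N$ of even automorphisms of the target that fix these idempotents. For $N'\geq N$, restriction maps $Z_{N'}$ onto an orbit of the image of $G_{N'}$ in $G_N$. These images form a descending chain of closed subgroups, so they stabilize, and so do the images of the $Z_{N'}$ in $Z_N$. Hence the inverse limit of the $Z_N$ is nonempty. An element of it, cut down by a primitive even idempotent of $\msC_2$, gives the required isomorphism.

Finally, $\F_{n,\beta}$ has enough projectives and its objects have finite length. So $X\mapsto\bigoplus_\lambda\Hom(P(\lambda),X)$ is the stated equivalence.
\end{proof}

\begin{corollary}\label{cor:End}
If $\ul\lambda$ has $k$ cups and $z$ half-cups, then
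\[
\End_{\qn}(P(\lambda))\cong\C[x_1,\dots,x_k]/(x_1^2,\dots,x_k^2)\ot\Lambda(\xi_1,\dots,\xi_z)\ot\msC_\kappa.
\]
\end{corollary}

\begin{corollary}\label{cor:blocks}
A block of $\F_n$ and a block of $\F_{n'}$ are equivalent as supercategories if and only if they have the same atypicality and $n-n'$ is even. If they have the same atypicality and $n-n'$ is odd, then each is equivalent to the category of $\msC_1$-modules in the other.
\end{corollary}

\begin{proof}
Only the necessity of the conditions needs comment. A block determines $2^\kappa=\dim\End(L(\lambda))$ and $2^{\ell+\kappa}=\max_\lambda\dim\End(P(\lambda))$.
\end{proof}

The first statement should be compared with the classification in \cite[Thm.~5.8]{S}. The second lifts to the level of categories the relation between Ext-quivers found in \cite{GS} for the standard block of $\qn$ and the principal block of $\mathfrak q(n-1)$.

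\vskip3mm
\section{The Ext-quiver of $Q(n)$}

\begin{definition}\label{def:adjacent}
Two cup diagrams are {\it adjacent} if they differ in exactly one of the following ways, where $p<q<r<s$ are free vertices.
\begin{enumerate}
\item One has the cup $(p,q)$, and the other has half-cups at $p$ and $q$.
\item One has the cups $(p,q),(r,s)$, and the other has the cups $(p,s),(q,r)$.
\item One has the cup $(p,q)$ and a ray at $r$, and the other has a ray at $p$ and the cup $(q,r)$.
\end{enumerate}
\end{definition}

By \eqref{eq:deg}, the elements $\phi_{ab}$ of type (1) form a basis of the degree $1$ part of $\msA_\ell$, and those of types (2) and (3) have degree $2$.

\begin{lemma}\label{lem:generate}
If $a\neq b$ and $a\bar b$ is admissible, then $\phi_{ab}$ is a nonzero multiple of a product of elements $\phi_{cc'}$ with $c,c'$ adjacent.
\end{lemma}

\begin{proof}
Say that two diagrams are of type (4) if they differ as in (3), with half-cups in place of rays. For such $a,b$, let $c$ have half-cups at $p,q,r$ and agree with them elsewhere. The product $\phi_{ac}\phi_{cb}$ involves only the rules (S1) and (J1), so it is a nonzero multiple of $\phi_{ab}$.

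In general we use induction on $\deg\phi_{ab}$. Choose a shortest cup $(p,q)$ that belongs to just one of $a,b$. We assume that it belongs to $b$; the other case is symmetric. The vertices between $p$ and $q$ are paired by common cups. By Lemma \ref{lem:admissible}, either one of the two arcs of $a$ at $p$ and $q$ is a cup, or both are half-cups. Form $c$ from $a$ by replacing these two arcs with the cup $(p,q)$ and an arc joining their other ends. The latter arc is omitted if both ends are on the wall. Then $a,c$ are of one of the types (1)--(4). Every coloring of $a\bar b$ is a coloring of $c$, and \eqref{eq:deg} gives
\[
\deg\phi_{ab}=\deg\phi_{ac}+\deg\phi_{cb}.
\]
By Proposition \ref{prop:filtered}, $\phi_{ac}*\phi_{cb}$ is therefore a multiple of $\phi_{ab}$ and equals $\phi_{ac}\phi_{cb}$. By \eqref{eq:star}, it is nonzero provided that $w_{ac}w_{cb}\neq0$.

In $a\bar c$, each wall point of $\bar c$ is joined to a wall point of $a$. So for every $k\leq z(c)$ we have $w_{ac}g_k=\pm g_{k'}w_{ac}$ for some $k'$. Hence $\{u\in e_c\msC_\ell\mid w_{ac}u=0\}$ is a proper graded $(\msC_{cc},\msC_\ell)$-subbimodule of $e_c\msC_\ell$. It is zero because $\msC_\ell$ is simple.
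\end{proof}

\begin{theorem}\label{th:ext}
Let $\lambda\in\Z^n$ be dominant. Then $\mathrm{rad}\,P(\lambda)/\mathrm{rad}^2P(\lambda)$ is the direct sum of:
\begin{itemize}
\item[(i)] one copy of $L(\mu)$, up to parity, for each $\mu$ with the core of $\lambda$ such that $\ul\mu$ is adjacent to $\ul\lambda$;
\item[(ii)] one copy of $\Pi L(\lambda)$, if $\lambda$ has a zero entry.
\end{itemize}
\end{theorem}

\begin{proof}
Let $J$ be the part of $\msA_\ell$ of positive degree. By Theorem \ref{th:main}, it suffices to show that $J/J^2$ has a basis consisting of the $\phi_{ab}$ with $a,b$ adjacent, and of one odd element of $1_aJ1_a$ for each $a$ with $z(a)>0$.

Let $a\neq b$. Each decoration on $a\bar b$ is produced by multiplying by an element of $1_aJ1_a$ or $1_bJ1_b$. By Lemma \ref{lem:generate}, the space $1_a(J/J^2)1_b$ is thus zero unless $a,b$ are adjacent, and then it is spanned by $\phi_{ab}$. In type (1), $\phi_{ab}\notin J^2$ by degree. The degree $2$ part of $J^2$ is spanned by products of two elements of type (1). A change of type (1) adds or removes one cup and moves no ray, so two of them cannot have the effect of (2) or (3). Hence $\phi_{ab}\notin J^2$ in these types as well.

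The algebra $1_a\msA_\ell1_a$ is generated by the $x_C$ for the cups $C$ of $a$, and by $\xi_1,\dots,\xi_{z(a)}$ for its half-cups. We show that $x_C\in J^2$, by induction on the number of cups enclosing $C$. If $C$ lies immediately inside a cup $C'$, change these two cups as in (2) to obtain $b$. Then $\phi_{ab}\phi_{ba}\sim x_C+x_{C'}$. If $C$ is outermost and has a ray on its left, change $C$ and the nearest such ray as in (3). Then $\phi_{ab}\phi_{ba}\sim x_C$. In the remaining case, replace $C$ by two half-cups, and let $\xi\in1_bJ1_b$ belong to one of them. Then $\phi_{ab}\,\xi\,\phi_{ba}\sim x_C$ by (J2).

Finally, the degree $2$ part of $1_aJ^21_a$ is spanned by the products $\phi_{ab}\phi_{ba}$ of type (1). If $z(b)>z(a)$, the product vanishes by (J2). Otherwise $b$ joins two consecutive half-cups of $a$, any such pair can occur, and the product is a nonzero multiple of $\xi_k-\xi_{k+1}$ by (S3). So the $\xi_k$ span a line modulo $J^2$ when $z(a)>0$.
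\end{proof}

\begin{example}
In the principal block of $\mathfrak q(3)$, the weight $0$ has three half-cups, and $\lambda^k=(k,0,-k)$ has the cup $(k,k+1)$ and one half-cup. The adjacent pairs are $\{0,\lambda^1\}$, $\{0,\lambda^2\}$, and $\{\lambda^k,\lambda^{k+1}\}$ for $k\geq2$, and every vertex has an odd loop. This is the quiver computed in \cite{GS}. In the same way, Example \ref{ex:small} gives their quiver for the standard block of $\mathfrak q(3)$.
\end{example}

\begin{remark}
Theorem \ref{th:main} describes the part of the centralizer $\End_{\qn}(\V^{r,s})$ that is supported on the projective summands of $\V^{r,s}$. We have not identified the $\msA_\ell$-modules that correspond to the other summands, and we have not treated the quantum case. Can those modules be used to give a graded diagram basis for the whole walled Brauer-Clifford superalgebra, as was done for the walled Brauer algebra in \cite{BS2}?
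\end{remark}

\end{document}
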